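\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Intersection of the Green currents of pseudo-automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a pseudo-automorphism of a compact K\"ahler manifold of any dimension. If $\lambda_1(f)>\lambda_2(f)$, we show that its Green currents $T^+$ and $T^-$ can always be intersected, and that $T^+\wedge T^-$ is an exponentially mixing hyperbolic measure of maximal entropy. Nothing is assumed about the indeterminacy sets. In dimension $3$ this applies to $f$ or to $f^{-1}$ whenever $\lambda_1(f)\neq\lambda_2(f)$, and it solves a problem of Truong for these maps. The inequality cannot be dropped: a blowup of $\PP^3$ along eleven lines has a pseudo-automorphism with $\lambda_1=\lambda_2>1$ for which no intersection of invariant currents is an invariant probability measure, and all of whose invariant measures have zero entropy.
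\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $k\geq2$. A pseudo-automorphism of $X$ is a bimeromorphic selfmap $f$ which is an isomorphism in codimension $1$. If $K_X$ is nef, every bimeromorphic selfmap is of this kind; for examples on rational manifolds see \cite{BK,BCK}. We write $I(f)$ for the indeterminacy set, $\lambda_p=\lambda_p(f)$ for the dynamical degrees, and $\lambda=\lambda_1$. An \emph{invariant measure} is a probability measure $\nu$ with $\nu(I(f))=0$ and $f_*\nu=\nu$.

For $k=3$ and $\lambda_1^2>\lambda_2$, Truong \cite[Theorem 2]{Tr} obtained, as cluster values of Ces\`aro means, positive closed currents $T^+$ and $T^-$ of bidegrees $(1,1)$ and $(2,2)$ such that
\[
f^*T^+=\lambda T^+,\qquad f_*T^-=\lambda T^-,\qquad \{T^+\}\cdot\{T^-\}=1.
\]
He left open whether the product $T^+\wedge T^-$ can be defined and gives an invariant measure. He also asked whether $T^\pm$ attract all smooth closed forms \cite[Question 1]{Tr}. These two problems are the subject of this paper.

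If $\lambda_1^2>\lambda_2$, then $\lambda$ is a simple eigenvalue of $f^*$ on $H^{1,1}(X,\mathbb R)$ and of $f_*$ on $H^{k-1,k-1}(X,\mathbb R)$. After rescaling $\omega$, there are eigenvectors $e^+$ and $e^-$ with
\begin{equation}\label{eq:norm}
e^+\cdot e^-=e^+\cdot\{\omega^{k-1}\}=\{\omega\}\cdot e^-=1
\end{equation}
(see Section 2). We begin with $T^+$.

\begin{theorem}\label{thm:plus}
Let $f$ be a pseudo-automorphism with $\lambda_1^2>\lambda_2$. Then $e^+$ contains exactly one positive closed current $T^+$. If $\max(\lambda_1,\lambda_2)^{1/2}<\tau<\lambda$, there is $C>0$ such that
\[
\big|\big\langle\lambda^{-n}(f^n)^*S-(\{S\}\cdot e^-)T^+,\Psi\big\rangle\big|
\leq C(\tau/\lambda)^n\|S\|\,\|\Psi\|_{C^2}
\]
for all $n\geq0$, all positive closed $(1,1)$ currents $S$ and all test forms $\Psi$.
\end{theorem}

Convergence for smooth forms was obtained in \cite{Ba} and \cite[Theorem 3]{Tr} under additional conditions on $e^+$ and on the graph of $f$. The next two theorems are our main results.

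\begin{theorem}\label{thm:wedge}
Let $f$ be a pseudo-automorphism with $\lambda_1>\lambda_2$.

a) There is a positive closed current $T^-$ in the class $e^-$ such that $\lambda^{-n}(f^n)_*\eta\to(e^+\cdot\{\eta\})T^-$, exponentially fast, for every smooth closed $(k-1,k-1)$ form $\eta$. Every quasi-psh function is integrable for $\omega\wedge T^-$, and $f_*T^-=\lambda T^-$.

b) The product $\mu=T^+\wedge T^-$, defined by means of a potential of $T^+$, is an invariant measure, and
\[
\mu=\lim_{i,j\to\infty}\lambda^{-i-j}(f^j)^*\omega\wedge(f^i)_*\omega^{k-1}.
\]
It has no mass on pluripolar sets, and it integrates $\log\dist(\cdot,\Sigma)$ for every non-empty analytic set $\Sigma$ of codimension $\geq2$.
\end{theorem}

The proof shows that $\mu$ is also the intersection of $T^+$ and $T^-$ in the sense of \cite[Section 4.2]{Tr}.

\begin{theorem}\label{thm:erg}
Let $f$ and $\mu$ be as in Theorem \ref{thm:wedge}, and let $\max(\lambda_2/\lambda,\lambda^{-1/2})<\delta<1$.

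a) The measure $\mu$ is exponentially mixing of all orders. More precisely, let $1\leq s<t$, let $n_1\leq\dots\leq n_t$ be integers, and let $\varphi_1,\dots,\varphi_t$ be real functions of $C^2$ norm at most $1$. Put $b=\prod_{l\leq s}\varphi_l\circ f^{n_l}$ and $a=\prod_{l>s}\varphi_l\circ f^{n_l}$. Then
\[
\Big|\int ab\,d\mu-\int a\,d\mu\int b\,d\mu\Big|\leq C_t\,\delta^{(n_{s+1}-n_s)/4}.
\]

b) The entropy of $\mu$ is $\log\lambda$, which is maximal. One Lyapunov exponent is at least $\frac12\log\lambda_1$, and the others are at most $-\frac12\log(\lambda_1/\lambda_2)$.

c) Let $P_n$ be the set of isolated fixed points of $f^n$ whose orbits avoid $I(f)$, counted with multiplicity. Then $\#P_n\leq\lambda^n+o(\lambda^n)$.
\end{theorem}

For automorphisms, the currents, the measure and its ergodic properties are due to Cantat \cite{Ca}, Dinh--Sibony \cite{DS2,DS3,DS4} and Bianchi--Dinh \cite{BiD}. In the presence of indeterminacy, the constructions of Bedford--Diller \cite{BD}, Diller--Dujardin--Guedj \cite{DDG} and De Th\'elin--Vigny \cite{dTV,dTV2} rest on a finite energy hypothesis, which restricts how closely certain orbits approach $I(f)$. Theorems \ref{thm:wedge} and \ref{thm:erg} need no such hypothesis.

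In a recent preprint, Luo and Zhou \cite[Theorem 1.1]{LZ} prove the following criterion. Suppose that a bimeromorphic map has a strictly largest dynamical degree $d$, that $\#P_n\leq d^n+o(d^n)$, and that it has an invariant measure of entropy $\log d$ integrating the logarithm of the distance to the critical and indeterminacy sets. Then there is only one such measure, it is Bernoulli, and both the isolated and the saddle periodic points equidistribute to it. Theorems \ref{thm:wedge} and \ref{thm:erg} supply all these hypotheses. Since $\lambda_1(f^{-1})=\lambda_2(f)$ in dimension $3$, we obtain the corollary below. It is the only statement here which depends on \cite{LZ}.

\begin{corollary}
Let $f$ be a pseudo-automorphism of a compact K\"ahler threefold with $\lambda_1\neq\lambda_2$, and let $d=\max(\lambda_1,\lambda_2)$. There is a unique invariant measure of entropy $\log d$ which integrates $\log\dist(\cdot,I(f))$. It is hyperbolic, Bernoulli and exponentially mixing, and it is the limit of $d^{-n}\sum\delta_x$, where $x$ runs over the saddle points in $P_n$.
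\end{corollary}

Here $\dist(\cdot,\emptyset)=1$. The corollary is Guedj's conjecture \cite[Conjecture 3.2]{Gu2} for these maps, with uniqueness understood within the stated class of measures. Our last result shows that the strict inequality is needed. In particular, the intersection problem has a negative answer under the sole assumption $\lambda_1^2>\lambda_2$.

\begin{theorem}\label{thm:ex}
There are a blowup $X$ of $\PP^3$ along eleven disjoint lines and a pseudo-automorphism $f$ of $X$, with $\lambda_1=\lambda_2>1$, having the following properties.

a) Every invariant measure has zero entropy.

b) Let $T^-\neq0$ be any positive closed $(2,2)$ current with $f_*T^-=\lambda T^-$ in the sense of \cite{Tr}. Then $T^-$ is a positive combination of finitely many curves, and the potential of $T^+$ is identically $-\infty$ on one of them. No invariant measure charges the support of $T^-$.
\end{theorem}

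The main observation is simple. On a resolution of the graph of $f$, the two projections have the same exceptional divisors, and a $(k-1,k-1)$ form coming from either factor vanishes on them. Therefore $f_*\eta$ differs from a smooth form on $X$ by $dd^c$ of a form which is \emph{smooth} on the resolution. This allows us to run the telescoping argument that Dinh and Sibony used for automorphisms \cite{DS2,DS3}, working on all models at once as in \cite{BFJ}. The finiteness of an energy of Bedford--Diller type is then a consequence.

Section 2 contains the preliminaries. In Section 3 we estimate the potentials of pushforwards and a kernel on $X\times X$. The theorems are proved in Section 4. Section 5 gives an example and discusses the remaining cases.

\section{Preliminaries}

\subsection{Positive currents and quasi-psh functions}

We use $dd^c=\frac i\pi\partial\bar\partial$. Positive means strongly positive, and $|R|\leq S$ means that $S\pm R\geq0$. The mass of a positive $(p,p)$ current is $\|R\|=\int R\wedge\omega^{k-p}$. Real cohomology classes are identified with their harmonic representatives; note that $\omega$ and $\omega^{k-1}$ are harmonic. Constants $C$ never depend on the indices $i,j,m,n,N,M$ or on $\eps$.

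The $\omega$-psh functions $v$ with $\sup v=0$ form a compact subset of $L^q$ for each $q<\infty$. They satisfy $\int e^{-\alpha v}\omega^k\leq C$ for a fixed $\alpha>0$. Every $\omega$-psh function is a decreasing limit of smooth ones. For these facts see \cite{GZ}.

Let $a$ be a smooth real function and $\beta$ a positive closed $(1,1)$ form. We write $a\prec\beta$ if
\[
|a|\leq1,\qquad |dd^ca|\leq\beta,\qquad da\wedge d^ca\leq\beta .
\]
By Cauchy--Schwarz, $a\prec\beta$ and $a'\prec\beta'$ imply $aa'\prec2(\beta+\beta')$.

Let $\gamma\leq-1$ be an $\omega$-psh function which is smooth outside its polar set $\Sigma$. Fix a smooth convex function $\rho$ equal to $\max(t,0)$ for $|t|\geq1$. For $M\geq2$ the \emph{truncations} $\gamma_M=\rho(\gamma+M)-M$ are smooth and $\omega$-psh. They decrease to $\gamma$ and are equal to $\gamma$ on $\{\gamma\geq1-M\}$.

\begin{lemma}\label{lem:cut}
For $0<\eps<1$ there is a smooth function $\chi_\eps\geq0$, equal to $0$ on $\{\gamma\leq-2/\eps\}$ and to $1$ on $\{\gamma\geq-1/\eps\}$, such that $\chi_\eps\prec\beta_\eps=C\eps\omega+dd^ch_\eps$. The functions $h_\eps$ are smooth, uniformly bounded, and tend to $0$ outside $\Sigma$ as $\eps\to0$.
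\end{lemma}

\begin{proof}
Take $\chi_\eps=\chi(\eps\gamma)$ for a fixed cutoff function $\chi$. Let $\sigma$ be smooth, convex and constant near $-\infty$, with $\sigma(0)=0$, $\sigma'\leq1$, and $\sigma',\sigma''>0$ on $[-2,-1]$. Then
\[
2\eps\omega+dd^c\sigma(\eps\gamma)\geq\eps\omega+\eps\sigma'(\eps\gamma)(\omega+dd^c\gamma)+\eps^2\sigma''(\eps\gamma)\,d\gamma\wedge d^c\gamma .
\]
A large fixed multiple of the left side can be taken as $\beta_\eps$.
\end{proof}

\subsection{Pseudo-automorphisms and dynamical degrees}

From now on $f$ is a pseudo-automorphism with $\lambda_1^2>\lambda_2$. Its iterates are pseudo-automorphisms, and $f:X\setminus I(f)\to X\setminus I(f^{-1})$ is biholomorphic. The operators $(f^n)^*$, $n\in\mathbb Z$, define an action of $\mathbb Z$ on positive closed $(1,1)$ currents and on $H^{1,1}$, because such currents have no mass in codimension $2$ (see \cite{BK,Tr}). Put $\deg_p(f^n)=\|(f^n)^*\omega^p\|$. The numbers $\lambda_p=\lim\deg_p(f^n)^{1/n}$ are bimeromorphic invariants and are log-concave in $p$ (see \cite{DS1}). In particular, if $\lambda_1>\lambda_2$ then $\lambda_1>\lambda_p$ for all $p\neq1$.

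By \cite{Tr2}, $\lambda$ is a simple eigenvalue of $f^*$ on $H^{1,1}$, and all other eigenvalues have modulus at most $\sqrt{\lambda_2}$. Let $A=\lambda^{-1}f^*$ act on harmonic $(1,1)$ forms, and let $B=\lambda^{-1}f_*$ be its adjoint. Choose eigenvectors with $e^+\cdot e^-=1$. For every $r>\sqrt{\lambda_2}/\lambda$ we have
\begin{equation}\label{eq:spec}
A^n\theta=(\theta\cdot e^-)e^++O(r^n),\qquad B^n\eta=(e^+\cdot\eta)e^-+O(r^n),
\end{equation}
uniformly for bounded $\theta$ and $\eta$. The class $\lim A^n\omega$ is pseudoeffective. It is non-zero because $A$ preserves the pseudoeffective cone and $\omega$ is interior to that cone. So $(\omega\cdot e^-)(e^+\cdot\omega^{k-1})>0$, and rescaling $\omega$ and $e^\pm$ gives \eqref{eq:norm}.

\subsection{Forms on models}

A \emph{model} is a bimeromorphic morphism $\pi:Z\to X$ from a compact K\"ahler manifold. The group $H^{1,1}(Z)$ is spanned by $\pi^*H^{1,1}(X)$ and the classes of the exceptional prime divisors. A \emph{b-form} is a smooth form on some model, identified with its pullbacks to higher models. Finitely many b-forms can always be placed on one model. The \emph{trace} of a b-form is its direct image on $X$, an $L^1$ form which is smooth outside an analytic set of codimension $\geq2$. Applying \cite[Lemma 2.2]{DN} to the traces gives
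\begin{equation}\label{eq:DN}
\int R\wedge\Xi\leq C\|R\|\,\|\Xi\|
\end{equation}
for positive closed b-forms of complementary bidegrees, where $C$ depends only on $(X,\omega)$.

Pullback by $f$ is an invertible operator $F$ on b-forms. It commutes with $d$, $d^c$ and $\wedge$, and it preserves positivity and integrals. For a form $\Phi$ on $X$, the traces of $F^n\Phi$ and $F^{-n}\Phi$ are $(f^n)^*\Phi$ and $(f^n)_*\Phi$. We put
\[
\Lambda=\lambda^{-1}F^{-1},\qquad S_n=\lambda^{-n}F^n\omega,\qquad \Omega_n=\Lambda^n\omega^{k-1}\qquad(n\geq0).
\]
By \eqref{eq:spec}, the masses of $S_n$ and $\Omega_n$ tend to $1$.

Suppose that $f^j\circ\pi$ is holomorphic. As neither $f^j$ nor $f^{-j}$ contracts a hypersurface, $\pi$ and $f^j\circ\pi$ have the same exceptional divisors $E$. Their images have dimension at most $k-2$, so
\begin{equation}\label{eq:vanish}
[E]\wedge F^j\eta=0\quad\text{for every $(k-1,k-1)$ form $\eta$ on $X$ and every $j\in\mathbb Z$.}
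\end{equation}

\subsection{Functions with exceptional poles}

Let $\cL$ be the space of real functions $u$ which, on some model, are locally the sum of a smooth function and $\sum c_E\log|s_E|$. Here the $E$ are exceptional prime divisors with local equations $s_E$, and the $c_E$ are real constants. On that model $dd^cu=Du+\sum c_E[E]$, where $Du$ is a closed b-form. On $X$, the current $dd^cu$ is the trace of $Du$. By the previous paragraph, $\cL$ is invariant under composition with $f^{\pm1}$, and $D(u\circ f)=F(Du)$. For the same reason, $\log J\in\cL$, where $F\omega^k=J\omega^k$.

The description of $H^{1,1}(Z)$ shows that every real closed $(1,1)$ b-form is $\theta+Du$, where $\theta$ is the class of its trace and $u\in\cL$. Write a K\"ahler form on a model carrying $u\in\cL$ as $\theta+Dv$. For large $c$, both $cv$ and $u+cv$ are $c\theta$-psh outside a set of codimension $2$, and hence on $X$. Thus every $u\in\cL$ is a difference of quasi-psh functions on $X$.

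If $\Sigma$ is an analytic set, gluing local generators of its ideal gives an $\omega$-psh function $\gamma\leq-1$ with logarithmic poles along $\Sigma$, smooth elsewhere \cite[Lemma 2.1]{DP}. It satisfies $|\log\dist(\cdot,\Sigma)|\leq C|\gamma|$. If $\Sigma$ has codimension $\geq2$, a principalization of the ideal shows that $\gamma\in\cL$.

\begin{lemma}\label{lem:ibp}
We have $\cL\subset W^{1,2}(X)$, and for $u,v\in\cL$
\[
\cE_n(u,v):=\int du\wedge d^cv\wedge\Omega_n=-\int u\,Dv\wedge\Omega_n .
\]
With $\cE_n(u)=\cE_n(u,u)$, we have $\cE_n(u\circ f^j)=\lambda^j\cE_{n+j}(u)$ for $j\geq0$.
\end{lemma}

\begin{proof}
The trace of a b-form of top degree has density in $L^p$ for some $p>1$, since a small negative power of $|\operatorname{Jac}\pi|$ is integrable. So the elements of $\cL$ lie in every $L^q$, $q<\infty$, and their Laplacians lie in some $L^p$, $p>1$. By Green's formula and H\"older's inequality, their regularizations by the heat semigroup are Cauchy in $W^{1,2}$. Passing to the limit gives the formula for $n=0$. The rest is a change of variables.
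\end{proof}

\section{Potentials of pushforwards and a kernel on the diagonal}

Throughout, $\tau$ is as in Theorem \ref{thm:plus}. When $\lambda_1>\lambda_2$, the number $\delta$ is as in Theorem \ref{thm:erg}.

\subsection{Potentials of pushforwards}

For a $(k-1,k-1)$ b-form $\Theta$, we write $\Theta=O_*(t)$ if $\Theta=dd^cV$ and $|V|\leq\Xi$, where $V$ is a b-form and $\Xi$ is a positive closed b-form with $\|\Xi\|\leq Ct$.

\begin{lemma}\label{lem:pair}
Let $\Theta=O_*(t)$.

a) If $\Phi$ is a real smooth $(1,1)$ form on $X$ and $dd^c\Phi\geq-R$ for a smooth positive closed form $R$, then $|\int\Phi\wedge\Theta|\leq Ct\|R\|$.

b) If $\beta,S$ are positive closed $(1,1)$ b-forms and $\varphi$ is $\beta$-psh on a model, then $|\int\varphi S\wedge\Theta|\leq Ct\|\beta\wedge S\|$.
\end{lemma}

\begin{proof}
In case b) put $\Phi=\varphi S$ and $R=\beta\wedge S$. On a model carrying all the data,
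\[
\int\Phi\wedge\Theta=\int(dd^c\Phi+R)\wedge V-\int R\wedge V .
\]
Since $dd^c\Phi+R$ is positive and $\Xi$ is closed, each term has modulus at most $\int R\wedge\Xi$. Now use \eqref{eq:DN}.
\end{proof}

\begin{proposition}\label{prop:key}
We have
\begin{equation}\label{eq:key0}
\Omega_n=B^n\omega^{k-1}+O_*\big((\tau^2/\lambda)^n\big).
\end{equation}
If $\lambda_1>\lambda_2$, then for bounded harmonic $(k-1,k-1)$ forms $\eta$ and $0\leq m\leq n\leq N$,
\begin{align}
\Lambda^n\eta&=\Lambda^mB^{n-m}\eta+O_*(\delta^m),\label{eq:key1}\\
\Lambda^n\eta&=(e^+\cdot\eta)\Omega_N+\zeta+O_*(\delta^n),\label{eq:key2}
\end{align}
where $\zeta$ is a harmonic form of norm $O(\delta^n)$.
\end{proposition}

\begin{proof}
Take a model $Z$ on which $f^{-1}$ is holomorphic, with a K\"ahler form $\omega_Z$. The form $\Lambda\eta-B\eta$ is smooth and closed on $Z$. It is orthogonal to $\pi^*H^{1,1}(X)$ by the definition of $B$, and to the exceptional divisors by \eqref{eq:vanish}. Its class is therefore zero. The $dd^c$-lemma gives a real smooth form $V(\eta)$ on $Z$, linear in $\eta$, such that $\Lambda\eta-B\eta=dd^cV(\eta)$. Hence
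\begin{equation}\label{eq:tel}
\Lambda^n\eta=\Lambda^mB^{n-m}\eta+\sum_{j=m}^{n-1}dd^c\Lambda^jV(B^{n-1-j}\eta).
\end{equation}
We have $|V(\eta)|\leq C\|\eta\|_\infty\omega_Z^{k-2}$. By \eqref{eq:DN},
\[
\|F^{-j}\omega_Z^{k-2}\|=\int\omega_Z^{k-2}\wedge F^j\omega^2\leq C\deg_2(f^j).
\]
So the $j$-th term in \eqref{eq:tel} is $O_*(\lambda^{-j}\deg_2(f^j)\|B^{n-1-j}\eta\|_\infty)$. The powers of $B$ are bounded, and summing gives \eqref{eq:key0} and \eqref{eq:key1}.

If $e^+\cdot\eta=0$, use \eqref{eq:spec} with $r<\delta$. Then $B^n\eta=O(\delta^n)$, and \eqref{eq:tel} gives $\Lambda^n\eta=B^n\eta+O_*(\delta^n)$. Applying this to $\eta-(e^+\cdot\eta)B^{N-n}\omega^{k-1}$ and using \eqref{eq:key1}, we get \eqref{eq:key2}.
\end{proof}

Suppose that $\lambda_1>\lambda_2$. Let $\beta,S$ be as in Lemma \ref{lem:pair}, and let $\varphi\geq0$ be a difference of two $\beta$-psh functions. Since $|B^l\omega^{k-1}|\leq C\omega^{k-1}$ for all $l$, \eqref{eq:key1} yields
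\begin{equation}\label{eq:star}
\int\varphi S\wedge\Omega_n\leq C\int\varphi S\wedge\Omega_m+C\delta^m\|\beta\wedge S\|\qquad(n\geq m),
\end{equation}
with $C$ independent of $\varphi$, $\beta$ and $S$.

\subsection{A kernel on the diagonal}\label{sub:kernel}

Let $p_1,p_2$ be the projections of $X\times X$, with coordinates $(x,y)$, and put $\widehat\omega=\omega(x)+\omega(y)$. Let $W$ be the blowup of the diagonal $\Delta$, with exceptional divisor $\widehat\Delta$. For a small $c>0$ and a suitable Hermitian metric, the function $\phi=c\log\|s_{\widehat\Delta}\|\leq-1$ satisfies $\widehat\omega+dd^c\phi=\kappa+c[\widehat\Delta]$, where $\kappa$ is K\"ahler on $W$. On $X\times X$, the function $\phi=c\log\dist(x,y)+O(1)$ is $\widehat\omega$-psh. Using its truncations, put
\[
\kappa_M=\widehat\omega+dd^c\phi_M,\qquad K_M=-\phi_M\kappa_M^{k-1},\qquad K=-\phi\kappa^{k-1}.
\]
The forms $K_M$ are smooth and positive, they agree with $K$ outside shrinking neighborhoods of $\Delta$, and $dd^cK_M\geq-\kappa_M^k$. Both $\kappa$ and $d\phi\wedge d^c\phi$ are $O(\dist(x,y)^{-2})$. Hence the coefficients of $K_M$ are bounded, uniformly in $M$, by the integrable kernel $C|\phi|\dist(x,y)^{2-2k}$.

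Let $\alpha_\Delta$ be the harmonic form in the class of $\Delta$. By a result of Gillet and Soul\'e (see \cite[Section 2.1]{DS3}), there is a smooth closed form $\xi$ on $W$ such that $[\widehat\Delta]\wedge\xi$ is cohomologous to the pullback of $\alpha_\Delta$ and has direct image $[\Delta]$. The $dd^c$-lemma on $W$ then gives
\begin{equation}\label{eq:green}
[\Delta]=\alpha_\Delta+dd^cG,\qquad |G|\leq CK,
\end{equation}
where $G$ is the sum of $c^{-1}\phi\xi$ and a smooth form on $W$. Fix dual bases $(\theta_l)$ of $H^{1,1}$ and $(\eta_l)$ of $H^{k-1,k-1}$.

\begin{proposition}\label{prop:bil}
Assume that $\lambda_1>\lambda_2$. Write $S_N=A^N\omega+Dv_N$ with $\sup v_N=-1$. If $a\prec\beta$ and $b\prec\beta'$ on some model, then
\begin{multline*}
\Big|\int ab\,S_N\wedge\Omega_N-\sum_l\int aS_N\wedge\eta_l\int b\,\theta_l\wedge\Omega_N\Big|\\
\leq C\|\beta\wedge S_N\|+C\int|v_N|\,\beta'\wedge\Omega_N ,
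\end{multline*}
where $C$ depends only on $f$ and $\omega$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:K1}
\int K\wedge R(x)\wedge\Omega_N(y)\leq C\|R\|
\end{equation}
when $R$ is the trace of a positive closed $(2,2)$ b-form. The $(1,1)$ form $\Phi=(p_2)_*(K_M\wedge p_1^*R)$ is smooth and positive. Its mass is at most $C\|R\|$ by the bound on the coefficients of $K_M$. Moreover $dd^c\Phi\geq-(p_2)_*(\kappa_M^k\wedge p_1^*R)$, and a computation in cohomology bounds the mass of the last form by $C\|R\|$. So $\int\Phi\wedge\Omega_N\leq C\|R\|$, by Lemma \ref{lem:pair} and \eqref{eq:key1} with $m=0$. Fatou's lemma gives \eqref{eq:K1}.

Next, let $y$ be a point near which $v_N$ is smooth. On the slice $X\times\{y\}$, integration by parts gives
\[
\int K_M\wedge S_N=\int K_M\wedge A^N\omega+\int v_N\,dd^cK_M\leq C+\int|v_N|\kappa_M^k .
\]
On this slice $\kappa_M^k$ has total mass $\int\omega^k$, and equals $\kappa^k$ outside shrinking neighborhoods of $y$. The form $\kappa^k$ is smooth on the blowup of $y$, so its density is $O(\dist(\cdot,y)^{2-2k})$, uniformly in $y$. The $v_N$ are bounded in every $L^q$. Letting $M\to\infty$ and using H\"older's inequality, we find
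\begin{equation}\label{eq:K2}
\int_{X\times\{y\}}K\wedge S_N\leq C|v_N(y)| .
\end{equation}

Choose an analytic set of codimension $\geq2$ outside which all the data are smooth, and apply Lemma \ref{lem:cut} to a function $\gamma$ with poles along it. The forms $\chi_\eps aS_N$ and $\chi_\eps b\,\Omega_N$ are smooth on $X$, so we may test \eqref{eq:green} against their tensor product. Since
\[
(\chi_\eps a)(x)\,(\chi_\eps b)(y)\prec4(\beta+\beta_\eps)(x)+4(\beta'+\beta_\eps)(y),
\]
estimates \eqref{eq:K1} and \eqref{eq:K2} prove the proposition for $\chi_\eps a$, $\chi_\eps b$, $\beta+\beta_\eps$ and $\beta'+\beta_\eps$. It remains to let $\eps\to0$. We have $\|\beta_\eps\wedge S_N\|=O(\eps)$. By Lemma \ref{lem:ibp} and dominated convergence,
\[
\int v_N\beta_\eps\wedge\Omega_N=C\eps\int v_N\omega\wedge\Omega_N+\int h_\eps Dv_N\wedge\Omega_N\longrightarrow0 .\qedhere
\]
\end{proof}

\section{Proofs of the main results}

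\subsection{Proof of Theorem \ref{thm:plus}}

Let $u\in\cL$. It is a difference of quasi-psh functions, and $Du$ is a difference of positive closed b-forms. By Lemmas \ref{lem:ibp} and \ref{lem:pair} and by \eqref{eq:key0},
\begin{equation}\label{eq:en}
\cE_0(u\circ f^n)=-\lambda^n\int u\,Du\wedge\Omega_n\leq C_u\tau^{2n}.
\end{equation}
By Poincar\'e's inequality, $u\circ f^n$ is within $O(\tau^n)$ of its mean $m_n$ in $L^2$. Take a smooth probability measure $\nu$ with compact support in $X\setminus I(f)$. Then $f_*\nu$ is also smooth, and $\int u\circ f^{n+1}d\nu=\int u\circ f^n\,d(f_*\nu)$. So $m_{n+1}-m_n=O(\tau^n)$, and
\begin{equation}\label{eq:W12}
\|u\circ f^n\|_{W^{1,2}}\leq C_u\tau^n\qquad(u\in\cL).
\end{equation}

As in the volume estimates of \cite{Gu1}, we pass to general quasi-psh functions by means of the Jacobian. Put $J_n=\prod_{j<n}J\circ f^j$. Since $\log J\in\cL$, we have $\|\log J_n\|_{L^1}\leq C\tau^n$. If $v$ is $\omega$-psh with $\sup v=0$, then
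\[
\int\exp(-\alpha v\circ f^n+\log J_n)\,\omega^k=\int e^{-\alpha v}\omega^k\leq C .
\]
Jensen's inequality gives, with $C$ independent of $v$,
\begin{equation}\label{eq:L1}
\|v\circ f^n\|_{L^1}\leq C\tau^n .
\end{equation}

For harmonic $\theta$ write $\lambda^{-1}F\theta=A\theta+D\psi(\theta)$, where $\psi(\theta)\in\cL$ is linear in $\theta$. By induction,
\begin{equation}\label{eq:un}
\lambda^{-n}F^n\theta=A^n\theta+Du_n(\theta),\qquad
u_n(\theta)=\sum_{j=0}^{n-1}\lambda^{-j}\psi(A^{n-1-j}\theta)\circ f^j .
\end{equation}
By \eqref{eq:W12}, the series $u^+=\sum_{j\geq0}\lambda^{-j}\psi(e^+)\circ f^j$ converges in $W^{1,2}$. Taking $r<\tau/\lambda$ in \eqref{eq:spec}, we get
\[
\|u_n(\theta)-(\theta\cdot e^-)u^+\|_{W^{1,2}}\leq C(\tau/\lambda)^n\|\theta\|_\infty .
\]
Put $T^+=e^++dd^cu^+$. A positive closed current is of the form $S=\theta+dd^cv$, with $\|\theta\|_\infty\leq C\|S\|$ and $\sup v=0$. The last estimate and \eqref{eq:L1} prove the inequality of the theorem. Taking $S=\omega$ shows that $T^+$ is positive.

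Finally, let $S$ be a positive closed current in $e^+$. Then $\lambda^n(f^{-n})^*S$ is another one, and its mass is $1$. Applying the inequality to it and letting $n\to\infty$ gives $S=T^+$. In particular $f^*T^+=\lambda T^+$.\qed

\subsection{Proof of Theorem \ref{thm:wedge}}

a) By \eqref{eq:key2} and Lemma \ref{lem:pair} a), the traces of the $\Omega_n$ converge to a positive closed current $T^-$ in $e^-$. For the same reason, $\lambda^{-n}(f^n)_*\eta$ tends to $(e^+\cdot\eta)T^-$ at the rate $\delta^n$ when $\eta$ is harmonic. A general closed form differs from a harmonic one by $dd^cV$ with $V$ smooth, and $\Lambda^ndd^cV=O_*(\delta^n)$ as in Proposition \ref{prop:key}. This proves the convergence.

Letting $n\to\infty$ in \eqref{eq:key1}, we obtain
\[
\Big|\int v\,\omega\wedge(T^--\Lambda^me^-)\Big|\leq C\delta^m
\]
for all smooth $\omega$-psh functions $v$. By decreasing approximation this holds for all $\omega$-psh functions, which are therefore integrable for $\omega\wedge T^-$. It follows also that \eqref{eq:star} holds for $\Omega_\infty:=T^-$, when $S=\omega$ and $\beta$ is a multiple of $\omega$.

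The equality $f_*T^-=\lambda T^-$ is clear on $X\setminus I(f^{-1})$. As $T^-$ has no mass on proper analytic sets, it holds on $X$ when $f_*T^-$ is defined by trivial extension. For $k=3$ it also holds for the operator of \cite[Theorem 1]{Tr}, since that operator is continuous and compatible with iteration.

\medskip
b) \emph{Step 1: continuity of the product.} By a), the positive measure $R\wedge T^-=\theta\wedge T^-+dd^c(vT^-)$ is defined for every positive closed current $R=\theta+dd^cv$. We claim that
\begin{equation}\label{eq:cont}
R_l\wedge\Omega_{n_l}\longrightarrow R\wedge T^-
\end{equation}
whenever positive closed $(1,1)$ currents $R_l$ tend to $R$ and $n_l\to\infty$. The value $n_l=\infty$ is allowed.

Let $v_l$ and $v$ be the potentials of mean zero. They are $c\omega$-psh for a fixed $c$, and $v_l\to v$ in every $L^q$. It suffices to prove that $v_l\Omega_{n_l}\to vT^-$. Let $v'$ be smooth and $c\omega$-psh. Apply \eqref{eq:star} to $|v_l-v'|=2\max(v_l,v')-(v_l+v')$. Since $\omega\wedge\Omega_m$ has density in some $L^p$, $p>1$, we get
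\[
\limsup_l\int|v_l-v'|\,\omega\wedge\Omega_{n_l}\leq C\int|v-v'|\,\omega\wedge\Omega_m+C\delta^m .
\]
The right side also bounds $\int|v-v'|\,\omega\wedge T^-$. It can be made arbitrarily small by choosing first $m$ and then $v'$. As $v'\Omega_{n_l}\to v'T^-$, the claim follows.

If $R$ is the trace of $S_j$, then \eqref{eq:vanish} shows that $R\wedge\Omega_i$ is the trace of the b-form $\nu_{i,j}:=S_j\wedge\Omega_i$. So $\nu_{i,j}\to\mu$ as $i,j\to\infty$, and the mass of $\mu$ is $e^+\cdot e^-=1$. Also, suppose that $R_l^+-R_l^-\to T^+$, where the $R_l^\pm$ are positive closed of bounded mass. Applying \eqref{eq:cont} along subsequences gives $(R_l^+-R_l^-)\wedge T^-\to\mu$. Thus $\mu$ is the intersection in the sense of \cite{Tr}.

\medskip
\emph{Step 2: energy.} For $u\in\cL$ put $\|u\|_*=\sup_n\cE_n(u)^{1/2}$. This seminorm is finite, by the argument for \eqref{eq:en} with \eqref{eq:key1} in place of \eqref{eq:key0}. By Lemma \ref{lem:ibp}, $\|u\circ f^j\|_*\leq\lambda^{j/2}\|u\|_*$. Take $r<\lambda^{-1/2}$ in \eqref{eq:spec}. Then \eqref{eq:un} gives, for bounded $\theta$ and $N\geq n$,
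\begin{equation}\label{eq:ustar}
\|u_n(\theta)\|_*\leq C,\qquad\|u_n(\theta)-(\theta\cdot e^-)u_N(\omega)\|_*\leq C\lambda^{-n/2}.
\end{equation}
Since $S_j=A^j\omega+Du_j(\omega)$, Lemma \ref{lem:ibp} and Cauchy--Schwarz show that
\begin{equation}\label{eq:sob}
\int w\,d\nu_{i,j}\leq C\int w\,\omega\wedge\Omega_i+C\cE_i(w)^{1/2}\qquad(w\in\cL,\ w\geq0).
\end{equation}

\emph{Step 3: integrability.} Let $\gamma\in\cL$ be the function attached to $\Sigma$ in Section 2.4, and put $w_M=\gamma_M-\gamma\geq0$. For a fixed positive closed $(1,1)$ b-form $S$ and a fixed $m$, the integral $\int w_MS\wedge\Omega_m$ tends to $0$ as $M\to\infty$, by dominated convergence. By \eqref{eq:star}, $\sup_i\int w_MS\wedge\Omega_i\to0$. Moreover
\[
\cE_i(w_M)=\int w_M(D\gamma-dd^c\gamma_M)\wedge\Omega_i\leq\int w_M(D\gamma+\omega)\wedge\Omega_i .
\]
Take $S=\omega$ and $S=D\gamma+\omega$. Then \eqref{eq:sob} gives $\sup_{i,j}\int w_M\,d\nu_{i,j}\to0$. As $|\gamma|\leq2w_M$ on $\{\gamma\leq-2M\}$, we conclude that
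\begin{equation}\label{eq:UI}
\log\dist(\cdot,\Sigma)\text{ is uniformly integrable for the measures }\nu_{i,j},\quad i,j\geq0 .
\end{equation}
Hence this function lies in $L^1(\mu)$, and in particular $\mu(I(f))=0$. We can therefore pass to the limit in $f_*\nu_{i,j+1}=\nu_{i+1,j}$, and $\mu$ is invariant.

Finally, let $v\leq-1$ be smooth and $\omega$-psh, and put $w=\log(-v)$. Then $dw\wedge d^cw\leq\omega-dd^cw$, so $\cE_i(w)\leq C$. Since $0\leq w\leq|v|$, estimates \eqref{eq:sob} and \eqref{eq:star} give $\int\log(-v)\,d\mu\leq C(1+\|v\|_{L^1})$. By decreasing approximation this holds for all $\omega$-psh $v\leq-1$. So $\mu$ has no mass on pluripolar sets.\qed

\subsection{Proof of Theorem \ref{thm:erg}}

a) We use Proposition \ref{prop:bil}. The idea of estimating correlations on $X\times X$ is taken from \cite{DS4}. We need two bounds, valid for $p\geq0$ and $N\geq2p$:
\begin{equation}\label{eq:two}
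\|F^p\omega\wedge S_N\|\leq C\delta^p,\qquad\int|v_N|\,F^{-p}\omega\wedge\Omega_N\leq C\delta^{p/2}.
\end{equation}
The first quantity equals $\lambda^{-p}\int\omega\wedge S_{N-p}\wedge F^{-p}\omega^{k-2}$, which is at most $C\lambda^{-p}\deg_2(f^p)$ by \eqref{eq:DN}. For the second, put $m=\lceil p/2\rceil$ and choose $\tau$ with $\tau^3=\lambda^2\delta$; then $\lambda^{1/2}<\tau<\lambda$. We apply \eqref{eq:star} with $\beta=CF^p\omega$, and then \eqref{eq:sob}, \eqref{eq:L1} and the bound $\|v_N\|_*\leq C$ from \eqref{eq:ustar}. This gives
\begin{align*}
\int|v_N|\,F^{-p}\omega\wedge\Omega_N
&=\lambda^{-p}\int|v_N\circ f^p|\,\omega\wedge\Omega_{N-p}\\
&\leq C\lambda^{-p}\int|v_N\circ f^{p+m}|\,d\nu_{0,m}+C\delta^m\\
&\leq C\lambda^{-p}\tau^{p+m}+C\delta^m\leq C\delta^{p/2}.
\end{align*}

We may assume that the $\varphi_l$ are smooth. By invariance of $\mu$ we may also assume that $n_s\leq-n$ and $n_{s+1}\geq n$, where $n=\lfloor(n_{s+1}-n_s)/2\rfloor$. In the rest of the proof, constants may depend on $t$, and $N$ is large compared with all $|n_l|$. We have
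\[
a\prec\beta=C\sum_{l>s}F^{n_l}\omega,\qquad b\prec\beta'=C\sum_{l\leq s}F^{n_l}\omega .
\]
By \eqref{eq:two}, the error in Proposition \ref{prop:bil} is $O(\delta^{n/2})$. It remains to evaluate the main term.

Put $a'=a\circ f^{-n}$. Then $a'\prec F^{-n}\beta$, and $\|F^{-n}\beta\wedge S_{N-n}\|\leq C$ by \eqref{eq:two}. So \eqref{eq:key2} and Lemma \ref{lem:pair} b) give
\[
\int aS_N\wedge\eta_l=\int a'S_{N-n}\wedge\Lambda^n\eta_l=(e^+\cdot\eta_l)\int a'\,d\nu_{N,N-n}+O(\delta^n).
\]
Put $b'=b\circ f^n$. Then $\cE_{N-n}(b')\leq\int F^n\beta'\wedge\Omega_{N-n}\leq C$, because $\int F^{-q}\omega\wedge\Omega_i=\lambda^{-q}\|\Omega_{i-q}\|$ for $0\leq q\leq i$. So \eqref{eq:un}, \eqref{eq:ustar} and Cauchy--Schwarz give
\[
\int b\,\theta_l\wedge\Omega_N=\int b'\lambda^{-n}F^n\theta_l\wedge\Omega_{N-n}=(\theta_l\cdot e^-)\int b'\,d\nu_{N-n,N}+O(\delta^n).
\]
Now $\sum_l(e^+\cdot\eta_l)(\theta_l\cdot e^-)=1$. The functions $a,b,a',b'$ are bounded, and continuous outside a closed set of $\mu$-measure zero. Letting $N\to\infty$ and using the invariance of $\mu$ proves a).

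\medskip
b) Consider the probability measures
\[
\mu_n=\frac1n\sum_{i=0}^{n-1}(f^i)_*\frac{(f^n)^*\omega\wedge\omega^{k-1}}{\deg_1(f^n)}=\frac{1}{n\|S_n\|}\sum_{i=0}^{n-1}\nu_{i,n-i}.
\]
They converge to $\mu$, and by \eqref{eq:UI}
\[
\int\log\dist(\cdot,I(f))\,d\mu_n\longrightarrow\int\log\dist(\cdot,I(f))\,d\mu>-\infty .
\]
This is the hypothesis of \cite[Theorem 1]{dTV}, whose conclusion is $h_\mu(f)\geq\log\lambda_1$. On the other hand, no invariant measure has entropy greater than $\log\max_p\lambda_p=\log\lambda_1$ \cite{DS1,Gu2}.

By a), $\mu$ is ergodic. Since $f$ has no critical point outside $I(f)$, it integrates the logarithm of the distance to the critical and indeterminacy sets. For such a measure, of entropy $\log\lambda_1$ with $\lambda_1$ strictly dominant, De Th\'elin \cite[Corollaire 3]{dT} proves the stated bounds on the exponents.

\medskip
c) As in \cite{DNT}, we study the graphs $\Gamma_n$ of $f^n$. We first show that
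\begin{equation}\label{eq:graph}
\lambda^{-n}[\Gamma_n]\longrightarrow T^+(x)\otimes T^-(y).
\end{equation}
These currents have bounded mass, so it suffices to test them on forms $\Psi(x)\wedge\Phi(y)$. If $\Phi$ has bidegree $(p,q)$, the pointwise norm of $F^n\Phi$ is at most $C\|\bigwedge^pdf^n\|\,\|\bigwedge^qdf^n\|$. By Cauchy--Schwarz its $L^1$ norm is at most $C(\deg_p(f^n)\deg_q(f^n))^{1/2}$, which is $o(\lambda^n)$ unless $p=q=1$. Now let $\Phi$ be a positive $(1,1)$ form. Any cluster value of $\lambda^{-n}(f^n)^*\Phi$ is positive, and it is closed by the preceding estimate applied to $d\Phi$. Its class is $\langle T^-,\Phi\rangle e^+$ by Theorem \ref{thm:wedge} a). By the uniqueness in Theorem \ref{thm:plus}, it equals $\langle T^-,\Phi\rangle T^+$. This proves \eqref{eq:graph}.

We use the notation of Section \ref{sub:kernel}. Apply Lemma \ref{lem:cut} to $\phi$ on $X\times X$. For $M\geq1+2/\eps$, consider the smooth positive form
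\[
\Theta_\eps=(1-\chi_\eps)\kappa_M^k=\kappa_M^k-\chi_\eps\kappa^k .
\]
Its pairing with a closed current does not depend on $M$. Near a point of $P_n$ of multiplicity $m$, the restriction of $\phi$ to $\Gamma_n$ is $c\log|z-f^n(z)|+O(1)$. Its Monge--Amp\`ere measure therefore has an atom of mass $c^km$ there \cite[Chapter III]{De}. Letting $M\to\infty$, we obtain $c^k\#P_n\leq\int_{\Gamma_n}\Theta_\eps$. By \eqref{eq:graph},
\[
\limsup_n c^k\lambda^{-n}\#P_n\leq\langle T^-,\Phi_\eps\rangle,\qquad\Phi_\eps=(p_2)_*(\Theta_\eps\wedge p_1^*T^+).
\]
We have $dd^c\Phi_\eps\geq-(p_2)_*(\beta_\eps\wedge\kappa_M^k\wedge p_1^*T^+)$, and the last form has mass $O(\eps)$. By Lemma \ref{lem:pair} a) and \eqref{eq:key1} with $m=0$,
\[
\langle T^-,\Phi_\eps\rangle=\langle T^+\otimes e^-,\Theta_\eps\rangle+O(\eps).
\]
The pullback of $T^+(x)$ to $W$ has no mass on $\widehat\Delta$, since its potential is not identically $-\infty$ there. So, as $\eps\to0$, the right side tends to
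\[
\int_WT^+(x)\wedge e^-(y)\wedge(\widehat\omega^k-\kappa^k).
\]
Here we may replace $T^+$ by $e^+$. By King's formula, $(\widehat\omega+dd^c\phi)^k=\kappa^k+c^k[\Delta]$ on $X\times X$. Hence the integral equals $c^ke^+\cdot e^-=c^k$, and c) follows.\qed

\subsection{Proof of Theorem \ref{thm:ex}}

As in Guedj's examples of rational maps with small entropy \cite{Gu2}, we make the orbits drift to infinity. The new point is to arrange that infinity is a curve.

\medskip
\emph{Construction.} By McMullen \cite{Mc}, some blowup of $\PP^2$ at ten distinct points has an automorphism with first dynamical degree greater than $1$. Its periodic points are Zariski dense \cite{Xie}. So we can choose distinct periodic points $a_1,a_2$ outside the exceptional curves such that no line through $a_i$ contains two of the other eleven points. Blow up $a_1$ and $a_2$, and call the resulting surface $Y$ and the new exceptional curves $E_1,E_2$. An iterate of the automorphism lifts to an automorphism $g$ of $Y$ which preserves $E_1$ and $E_2$. Put $\lambda=\lambda_1(g)>1$.

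The pencils of lines through $a_1$ and $a_2$ define a morphism $Y\to Q=\PP^1\times\PP^1$. It is the blowup of eleven points $q_j$, no two of which have a common coordinate. The pullback of $\mathcal O(1,-1)$ to $Y$ is $L=\mathcal O(E_2-E_1)$, so $g^*L\simeq L$. Thus $g$ lifts to a bundle automorphism $f$ of $L$. Multiplying it by a large constant, we may assume that
\begin{equation}\label{eq:drift}
\|f(z)\|\geq2\|z\|\qquad(z\in L)
\end{equation}
for a fixed Hermitian metric. Let $U$ be the complement of the zero section in $L$.

Write the points of $\PP^3$ as $[x:y]$ with $x,y\in\mathbb C^2$, and let $\ell_1=\{x=0\}$ and $\ell_2=\{y=0\}$. The map $[x:y]\mapsto([x],[y])$ identifies $\PP^3\setminus(\ell_1\cup\ell_2)$ with the complement of the zero section in $\mathcal O(1,-1)$. The closures of the fibers over the $q_j$ are eleven disjoint lines, each meeting $\ell_1$ and $\ell_2$. Let $X$ be their blowup, with exceptional divisors $D_j$. The preimage of $\PP^3\setminus(\ell_1\cup\ell_2)$ in $X$ is $U$. Its complement $\Sigma$ is the union of the strict transforms of $\ell_1$ and $\ell_2$ and of two fibers in each $D_j$. Since $\Sigma$ is a curve, $f|_U$ defines a pseudo-automorphism $f$ of $X$.

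The map $f|_U$ also extends to an automorphism $\widehat f$ of $\widehat X=\PP(\mathcal O\oplus L)$. The cohomology of $\widehat X$ is a free module over that of $Y$, generated by $1$ and the invariant class of the zero section. Hence $\lambda_1(f)=\lambda_2(f)=\lambda$, and $\lambda$ is a simple eigenvalue of $\widehat f^*$ on $H^{1,1}(\widehat X)$.

\medskip
a) By \eqref{eq:drift} and Poincar\'e recurrence, $U$ carries no non-zero finite invariant measure. So an invariant measure on $X$ is supported on $\Sigma$. Its atoms are periodic points. The components of $\Sigma$ charged by its non-atomic part are not contained in $I(f)$, and $f$ permutes them birationally. An iterate of $f$ acts on each of them by a M\"obius transformation. The entropy is therefore zero.

\medskip
b) We use only that $f_*T^-=\lambda T^-$ holds on $X\setminus I(f^{-1})$ and in cohomology. Let $T_g$ be the Green current of $g$, with $g^*T_g=\lambda T_g$. It has continuous potentials and a nef class \cite{Ca,DS2}. Let $\widehat T=\theta+dd^cu$ be its pullback to $\widehat X$.

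Let $R$ be the trivial extension of $T^-|_U$ to $\widehat X$. It is a strict transform, hence a positive closed current (see \cite[Section 3]{DN}), and $\widehat f_*R=\lambda R$. Suppose that $R\neq0$. Since $\lambda$ is a simple eigenvalue, $\{\widehat T\}\cdot\{R\}\neq0$. So $\nu=\widehat T\wedge R$ is a non-zero finite $\widehat f$-invariant measure. Apply Lemma \ref{lem:cut} on $\widehat X$ to a function with poles along $\widehat X\setminus U$. Since $u$ is bounded and $R$ has no mass on this set,
\[
\int(1-\chi_\eps)\,d\nu=\int(1-\chi_\eps)\theta\wedge R-\int u\,dd^c\chi_\eps\wedge R\longrightarrow0 .
\]
Thus $\nu$ is carried by $U$, which is impossible. Hence $R=0$, and $T^-$ is a positive combination of components of $\Sigma$.

The class of $T^-$ is a positive multiple of $e^-$. Also $\{D_j\}\cdot e^-\geq0$ by \eqref{eq:spec}, because the classes $A^n\{D_j\}$ are pseudoeffective. A fiber of $D_j$ has intersection number $-1$ with $D_j$ and $0$ with the other $D_i$. So $T^-$ does not consist of fibers only, and it charges the strict transform of $\ell_1$ or of $\ell_2$.

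The current $\widehat T|_U$ extends across $\Sigma$ to a positive closed current which $f^*$ multiplies by $\lambda$. By Theorem \ref{thm:plus}, it is a positive multiple of $T^+$. Outside the $D_j$ it has the homogeneous potential
\[
d_1\log|x|+d_2\log|y|+w([x],[y]),
\]
where $w$ is quasi-psh on $Q$ and $(d_1,d_2)$ is the class of the image of $T_g$ in $Q$. The $d_i$ are the intersection numbers of $T_g$ with the fibers of the two pencils. They are positive by the Hodge index theorem, because an eigenclass of the lattice automorphism $g^*$ for $\lambda>1$ is not proportional to an integral class. So the potential of $T^+$ is $-\infty$ along both lines.

Finally, if $z\notin I(f)$, the Lelong number of $T^-$ at $f(z)$ is $\lambda^{-1}$ times its Lelong number at $z$. These numbers take only finitely many values, and they are positive on the support of $T^-$. So the forward orbit of every point of the support reaches $I(f)$. The set of such points is null for every invariant measure.\qed

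\section{An example and the remaining cases}

Theorems \ref{thm:wedge} and \ref{thm:erg} do apply to threefold maps which are not automorphisms. Let $Z\subset\PP^2\times\PP^2$ be a general hypersurface of bidegree $(1,2)$, and let $X\subset\PP^1\times Z$ be a general hypersurface of degree $(2,2,1)$. Then $X$ is a Calabi--Yau threefold. By the Lefschetz theorem, the three hyperplane classes $H_0,H_1,H_2$ form a basis of $H^{1,1}(X)$.

Forgetting any one of the three factors makes $\PP^1\times Z$ a conic bundle, and $X$ is a general hyperplane section of it. The smooth conics vary in dimension $3$ and impose three conditions on $X$, while the components of singular conics vary in dimension at most $2$ and impose two. So each projection has degree $2$ on $X$ and contracts only finitely many curves. The covering involution $\iota_i$ therefore fixes $H_j$ for $j\neq i$, and $H_i+\iota_i^*H_i$ is the pullback of the direct image of $H_i$. This gives
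\begin{gather*}
\iota_0^*H_0=-H_0+2H_1+H_2,\qquad\iota_1^*H_1=2H_0-H_1+5H_2,\\
\iota_2^*H_2=4H_0+5H_1-H_2 .
\end{gather*}
For $f=\iota_0\circ\iota_1\circ\iota_2$, the characteristic polynomial of $f^*$ on $H^{1,1}$ is $t^3-70t^2-40t+1$. Hence $\lambda_1\approx70.57$ and $\lambda_2=\lambda_1(f^{-1})\approx41.68$. No eigenvalue is a root of unity. So no positive iterate of $f$ preserves the non-zero class $c_2(X)$, and none is an automorphism.

When $\lambda_1=\lambda_2$, the equidistribution in Theorem \ref{thm:wedge} a) fails even for automorphisms. For $g\times\mathrm{id}$ on $Y\times\PP^1$, the limit obtained from $\omega_Y\wedge m$ depends on the smooth probability measure $m$ on $\PP^1$, and not only on its class.

Two questions in dimension $3$ are not answered here. First, if $\lambda_1<\lambda_2<\lambda_1^2$, we obtain the measure of maximal entropy from the Green currents of $f^{-1}$. We do not know whether the currents of $f$ attached to the smaller degree $\lambda_1$ can also be intersected. Second, the map in Theorem \ref{thm:ex} acts on a rational threefold and is birationally conjugate to an automorphism. We do not know whether the same failure can occur on every model, or on a threefold which is not uniruled.

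\end{document}
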